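# Beyond the annealed bound, the depinning transition has infinite order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the disordered copolymer with adsorption, which contains the pinning, wetting, Poland–Scheraga and copolymer models, for any loop exponent $\alpha>0$. We prove that whenever the quenched and annealed critical points differ, the free energy vanishes faster than every power at the quenched critical point. For pure power-law tails we prove stretched-exponential upper and lower bounds. For pinning models we also prove the converse: if the two critical points coincide, the transition has finite order. The proof shows that $1/(1+\alpha)$ is exactly the critical fractional moment, and then applies Toninelli's fractional moment bound around the critical disordered model.

## 1. Introduction

### The model

Let $K(n)>0$ satisfy $\sum_{n\ge1}K(n)\le1$ and $K(n)=n^{-1-\alpha+o(1)}$ with $\alpha>0$. Put
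$$\theta=\frac1{1+\alpha}.$$
Let $\omega,\tilde\omega$ be independent i.i.d. sequences, non-degenerate and with all exponential moments. For $\beta,\lambda\ge0$ and $h,\tilde h\in\mathbb R$, set
$$\zeta_n=e^{\beta\omega_n+h},\qquad S_n=-2\lambda\sum_{i=1}^n(\tilde\omega_i+\tilde h),\qquad \xi_{a,b}=K(b-a)\,\zeta_b\,\frac{1+e^{S_b-S_a}}2,$$
$$Z_{a,b}=\sum_{k\ge1}\ \sum_{a=i_0<\dots<i_k=b}\ \prod_{j=1}^k\xi_{i_{j-1},i_j},\qquad Z_{a,a}=1,\qquad Z_n=Z_{0,n}.$$
This is the partition function of Toninelli [T]. We call $(i_0,\dots,i_k)$ a path with $k$ steps, or $k$ contacts. The quenched and annealed free energies are $F=\lim\frac1n\log Z_n$ (a.s.) and $F^{\rm ann}=\lim\frac1n\log\mathbb EZ_n$. They satisfy $0\le F\le F^{\rm ann}$.

We vary one parameter $u$ and fix the others, in one of two directions:

- **(P)** $u=h$;
- **(C)** $u=-\tilde h$, with $\lambda>0$.

In both directions $\log Z_n$ is convex and nondecreasing in $u$. Let $u_c=\sup\{u:F(u)=0\}$, which we assume finite, and define $u_a\le u_c$ in the same way from $F^{\rm ann}$. The *pinning model* is (P) with $\lambda=0$. The *copolymer* is (C) with $\beta=h=0$. For these two models $u_a$ and $u_c$ are finite.

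### Previous results

The main theorem of [T], Theorem 2.1 there, can be stated as follows. If $s\in[\theta,1]$, $\sum K(n)^s<\infty$ and $g\ge0$, then
$$\sum_{n\ge1}e^{-gn}\,\mathbb E\,\xi_{0,n}^s\le1\quad\Longrightarrow\quad F\le g/s. \tag{1}$$
It gives $u_a<u_c$ for strong Gaussian disorder. This strict inequality is now known at every positive disorder strength, for regularly varying $K$, in the following cases:

- the pinning model with $\alpha>1/2$ [DGLT, AZ];
- the pinning model with $K(n)\sim cn^{-3/2}$ (see [GLT], and [BL] for the sharp criterion);
- the copolymer with any $\alpha>0$ [BGLT, BHO].

Variational formulas for $u_c$ are given in [ChH, BHO].

To my knowledge, the best general upper bound on $F$ near $u_c$ is the smoothing inequality of Giacomin and Toninelli [GT], extended by Caravenna and den Hollander [CH]:
$$F(u_c+\delta)\le C\delta^2. \tag{2}$$
Physicists predict that relevant disorder makes the transition of *infinite order*, meaning that $F(u_c+\delta)$ vanishes faster than every power of $\delta$. The predicted forms are $e^{-c/\delta}$ for the copolymer [Mon] and $e^{-c/\sqrt\delta}$ for pinning [TC, DR]. Infinite order has been proved for the $\alpha=0$ copolymer [BGL] and for the Derrida–Retaux toy recursion [C+]. In both, the critical point is explicit. The case of an implicitly known critical point is posed as an open problem in [BGL].

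### New results

**Theorem 1 (the critical fractional moment).**

(a) $F=0$ if and only if $\mathbb EZ_n^\theta\le1$ for all $n$.

(b) Suppose $u_a<u_c$. At $u=u_c$ and for every $q>\theta$, the moment $\mathbb EZ_n^q$ grows exponentially, while $\sum_nZ_n^q<\infty$ almost surely.

Part (a) is a form of the rare stretch argument of [BG, GT]. Part (b) is new. For pinning, $\sum_n Z_n<\infty$ was known for $h<h_c$ [Mou].

**Theorem 2 (infinite order).** If $u_a<u_c$, then $F(u_c+\delta)=O(\delta^k)$ as $\delta\downarrow0$, for every $k$.

For quantitative bounds we assume
$$c\,n^{-1-\alpha}\le K(n)\le C\,n^{-1-\alpha}. \tag{K}$$

**Theorem 3 (essential singularity).** Assume (K) and $u_a<u_c$. For small $\delta>0$,
$$F(u_c+\delta)\le\exp(-c\,\delta^{-\kappa}),$$
with $\kappa=1/(3+3\alpha)$ in direction (P) and $\kappa=1/(4+3\alpha)$ in direction (C). In direction (P) with $\beta>0$ and Gaussian $\omega$, one can take $\kappa=1/3$. If moreover $u_a>-\infty$, then
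$$F(u_c+\delta)\ge\exp\big(-C\delta^{-2}\log(1/\delta)\big).$$

**Theorem 4 (converse).** For the pinning model, if $u_a=u_c$, then $F(u_c+\delta)\ge\delta^C$ for small $\delta>0$. Hence the pinning transition has infinite order if and only if the quenched and annealed critical points differ.

By the results recalled above, Theorem 3 covers the classical simple random walk wetting and copolymer models at every positive disorder strength. We do not determine the exact exponent of the singularity, and we do not prove that $F$ is $C^\infty$ at $u_c$.

The main new tool is Lemma 9, which shows that the $\ell^q$ norm of $(Z_n)$ is controlled by its largest term whenever $\mathbb EZ_n^q$ grows exponentially. Studying a critical moment exponent through suprema of partition functions is inspired by the work of Junk and Lacoin on directed polymers [JL1, JL2]. Theorem 1(b) is an analogue of their identity $p^*(\beta_c)=1+2/d$.

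Constants $c,C$ depend only on the model and on parameters that have been fixed. Where an exponent $s$ or $q$ is allowed to vary, dependence on it is shown by a subscript. We use $(\sum x_i)^s\le\sum x_i^s$ for $s\le1$ without comment.

## 2. Preliminaries

Let $\mathcal F_n=\sigma(\omega_i,\tilde\omega_i:i\le n)$. We have $Z_{a,c}\ge Z_{a,b}Z_{b,c}$, and $Z_{b,c}$ is independent of $\mathcal F_b$ and distributed as $Z_{c-b}$. Hence, for $s\geq 0$,
$$\Lambda(s):=\lim_n\tfrac1n\log\mathbb EZ_n^s=\sup_n\tfrac1n\log\mathbb EZ_n^s<\infty.$$
By Jensen's inequality, $\Lambda(s)/s$ is nondecreasing and at least $F\ge0$. Define
$$p=\sup\{s\ge0:\Lambda(s)=0\},\qquad U_N=\max_{0\le n\le N}Z_n,\qquad\chi_N(s)=\sum_{n=0}^N\mathbb EZ_n^s .$$
Since $\mathbb EZ_n^s$ is continuous in $s$,
$$\mathbb EZ_n^s\le1\quad\text{for all $n$ and all finite }s\in[0,p]. \tag{3}$$
In particular, $F^{\rm ann}>0$ if and only if $p<1$.

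Let $\phi(s)=\mathbb Ee^{sS_1}$. The bound $Z_n\ge\frac12K(n)\zeta_ne^{S_n}$ gives $\phi(s)\le e^{\Lambda(s)}$. If $\lambda>0$, then $\phi$ is strictly convex with $\phi(0)=1$, so $\phi(s)<1$ for $0<s<p$. Also, locally uniformly in $u$,
$$\mathbb E\,\xi_{0,n}^s\le CK(n)^s\big(1+\phi(s)^n\big)\qquad(0<s\le1). \tag{4}$$

**Lemma 5 (rare stretches).** Fix $0<\theta'<\theta$, or $\theta'=\theta$ if (K) holds. For all $\ell\ge1$ and $t>0$, locally uniformly in $u$,
$$\mathbb P(Z_\ell\ge t)\le C\ell\,\max(t^{-\theta'},F).$$

*Proof.* Let $\pi=\mathbb P(Z_\ell\ge t)>0$ and $L=\ell+1$. Call the block $((k-1)L,kL]$ good if $Z_{(k-1)L+1,kL}\ge t$. The gaps $G_i$ between the indices of consecutive good blocks are i.i.d. with mean $1/\pi$.

Keep only the paths that jump from the end of each good block (or from $0$) to the first site of the next good block. Such a jump has length at most $G_iL$, so its weight is at least $c(G_iL)^{-1/\theta'}\zeta$. Here $\zeta$ is the weight of the landing site, and these weights are independent of which blocks are good. The law of large numbers and $\mathbb E\log G_1\le\log(1/\pi)$ give
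$$F\ge\frac\pi L\Big(\log t-\frac1{\theta'}\log\frac L\pi-C\Big).$$
If the bracket is at least $1$, then $\pi\le LF$. Otherwise $\pi\le C'Lt^{-\theta'}$. ∎

*Proof of Theorem 1(a).* If $F=0$, Lemma 5 gives $\mathbb EZ_\ell^s\le C_s\ell$ for each $s<\theta$. Thus $p\ge\theta$, and (3) applies. The converse follows from $F\le\Lambda(\theta)/\theta$. ∎

The next criterion reduces to (1) for $T=1$, and to the criterion of [DGLT] for constant $T$.

**Lemma 6.** Let $0<s\le1$ and $g\ge0$, and let $T$ be a stopping time with values in $\{1,\dots,N\}$. If
$$\rho:=\sum_{0\le a<b}e^{-gb}\,\mathbb E\big[(Z_a\xi_{a,b})^s;\ a<T\le b\big]\le1,$$
then $\Lambda(s)\le g$.

*Proof.* For $n\ge N$, every path from $0$ to $n$ has exactly one step $(a,b)$ with $a<T\le b$. So $Z_n=\sum_{a<T\le b\le n}Z_a\xi_{a,b}Z_{b,n}$. Since $\{a<T\le b\}\in\mathcal F_b$, the numbers $x_n=e^{-gn}\mathbb EZ_n^s$ satisfy $x_n\le\rho\max_{k<n}x_k$ for $n\geq N$. They are therefore bounded. ∎

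**Lemma 7 (lower bound at criticality).** Let $u=u_c$ and $s\in(\theta,1]$, and suppose that $\lambda=0$ or $\phi(s)<1$. Put $\sigma=\sigma(s)=\min\{1,\frac12(s/\theta-1)\}$. Then
$$\chi_N(s)\ge\frac{c\,N^\sigma}{\sum_{n\ge1}n^\sigma K(n)^s},$$
where the series converges and $c$ does not depend on $s$ or $N$.

*Proof.* The series converges because $s/\theta-\sigma>1$. For $T=k$ and $g=0$, the quantity in Lemma 6 is
$$\rho_k(u)=\sum_{a<k}\mathbb EZ_a^s\sum_{n\ge k-a}\mathbb E\,\xi_{0,n}^s .$$
We have $\phi(s)\le1$ for $u$ near $u_c$, so $\rho_k$ is continuous at $u_c$ by (4) and dominated convergence. For $u>u_c$ we have $F>0$, so Lemma 6 forces $\rho_k(u)>1$. Hence $\rho_k(u_c)\ge1$. Summing over $1\le k\le N$ gives
$$N\le C\chi_N(s)\sum_n\min(n,N)K(n)^s.$$
Finally, use $\min(n,N)\le N^{1-\sigma}n^\sigma$. ∎

## 3. The critical fractional moment

**Lemma 8.** For $0<s<r$, we have $\mathbb EU_N^s\le e^{N\Lambda(r)}\,\dfrac r{r-s}$.

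*Proof.* Let $t>1$. Restart the process at the first $n$ with $Z_n\ge t$, and repeat this $k$ times. Supermultiplicativity and the strong Markov property give the first inequality below. A union bound and Markov's inequality give the second:
$$\mathbb P(U_N\ge t)^k\le\mathbb P(U_{kN}\ge t^k)\le kN\,e^{kN\Lambda(r)}\,t^{-kr}.$$
Taking $k$-th roots and letting $k\to\infty$ yields $\mathbb P(U_N\ge t)\le e^{N\Lambda(r)}t^{-r}$. Now integrate against $st^{s-1}dt$. ∎

**Lemma 9 (the sum is controlled by the maximum).** If $\Lambda(q)>0$, then for all $N\ge1$ and $0<s\le q$,
$$\mathbb E\Big(\sum_{n=0}^NZ_n^q\Big)^{s/q}\le C_q\,\mathbb EU_N^s .$$
Consequently, by Hölder's inequality,
$$\chi_N(s)\le 2C_q\,N^{1-s/q}\,\mathbb EU_N^s. \tag{5}$$

*Proof.* Choose $\ell$ with $\mu:=\mathbb EZ_\ell^q\ge2$, and let $v=\operatorname{Var}(Z_\ell^q)<\infty$. It suffices to bound the sum over each residue class modulo $\ell$.

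Fix $0\le i\le\min(\ell-1,N)$ and let $J=\lfloor(N-i)/\ell\rfloor$. Define
$$X_k=Z_{i+k\ell}^q,\qquad Y_k=Z_{i+k\ell,\,i+(k+1)\ell}^q,\qquad\Sigma=\sum_{k=0}^JX_k,\qquad M=\sum_{k<J}X_k(\mu-Y_k).$$
Since $X_{k+1}\ge X_kY_k$,
$$\Sigma\ge\sum_{k<J}X_kY_k=\mu(\Sigma-X_J)-M\ge2(\Sigma-X_J)-M .$$
Therefore $\Sigma\le2U_N^q+|M|$.

The variable $M$ is the terminal value of a martingale with predictable quadratic variation
$$V=v\sum_{k<J}X_k^2\le v\,U_N^q\,\Sigma.$$
We use a classical argument of Burkholder and Gundy [BuG]. Stop the martingale just before its predictable variation exceeds $x^2$. Chebyshev's inequality then gives
$$\mathbb P(|M|>x)\le\mathbb P(V>x^2)+x^{-2}\,\mathbb E\min(V,x^2).$$
Put $r=s/q\le1$ and integrate against $rx^{r-1}dx$. This gives $\mathbb E|M|^r\le(1+\frac2{2-r})\mathbb EV^{r/2}\le3\,\mathbb EV^{r/2}$. By Cauchy–Schwarz,
$$\mathbb E\Sigma^r\le2\,\mathbb EU_N^s+3v^{r/2}\big(\mathbb EU_N^s\ \mathbb E\Sigma^r\big)^{1/2}.$$
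All terms are finite, so $\mathbb E\Sigma^r\le(4+9\max(1,v))\,\mathbb EU_N^s$. ∎

Combining (5) with Lemma 8 for $r=p$, we obtain
$$\chi_N(s)\le C_{s,q}\,N^{1-s/q}\qquad\text{whenever }0<s<p<q. \tag{6}$$

*Proof of Theorem 1(b).* At $u_c$ we have $F=0<F^{\rm ann}$, so $\theta\le p<1$.

Suppose $p>\theta$. Since $\sigma(p)>0$, we can choose $\theta<s<p<q$ with $1-s/q<\sigma(s)$. Lemma 7 applies because $s<p$. It gives $\chi_N(s)\ge c_sN^{\sigma(s)}$, which contradicts (6).

Hence $p=\theta$, and $\Lambda(q)>0$ for every $q>\theta$. Lemmas 8 and 9 and monotone convergence then give $\mathbb E(\sum_{n\ge0}Z_n^q)^{s/q}<\infty$ for $s<\theta$. ∎

## 4. Expansion around the critical model

In Sections 4 and 5 we assume $u_a<u_c$. Unprimed quantities refer to $u_c$, and primed quantities to $u_c+\delta$, with $0<\delta\le1$. For $s\in[\theta/2,\theta)$ put
$$\varepsilon=\frac{\mathbb E(\zeta_1'-\zeta_1)_+^s}{\mathbb E\zeta_1^s}\ \ \text{in direction (P)},\qquad\varepsilon=\sum_{n\ge1}\mathbb E(\xi'_{0,n}-\xi_{0,n})^s\ \ \text{in direction (C)}.$$
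In direction (P) we allow any coupling in which the pairs $(\zeta_n,\zeta_n')$ are i.i.d. and independent of $\tilde\omega$.

**Lemma 10.** If $\varepsilon\,(\chi_{N^2}(s)+1)<1$, then $sF(u_c+\delta)\le\Lambda_{u_c+\delta}(s)\le1/N$.

*Proof.* By (3),
$$\mathcal X:=\sum_{n\ge0}e^{-n/N}\mathbb EZ_n^s\le\chi_{N^2}(s)+Ne^{-N}\le\chi_{N^2}(s)+1.$$

In direction (C), write $\xi'=\xi+D$ with $D\ge0$, and expand:
$$Z_n'=\sum_{k\ge0}\ \sum_{0\le a_1<b_1\le a_2<\dots<b_k\le n}Z_{0,a_1}D_{a_1,b_1}Z_{b_1,a_2}\cdots D_{a_k,b_k}Z_{b_k,n}.$$

In direction (P), use $\zeta_i'\le\zeta_i+(\zeta_i'-\zeta_i)_+$ for $i<n$, and expand:
$$Z_n'\le\sum_{k\ge0}\ \sum_{0=i_0<\dots<i_k<n}\Big(\prod_{j=1}^k\frac{Z_{i_{j-1},i_j}}{\zeta_{i_j}}\,(\zeta'_{i_j}-\zeta_{i_j})_+\Big)\frac{Z_{i_k,n}}{\zeta_n}\,\zeta_n' .$$
Note that $Z_{a,b}/\zeta_b$ does not depend on $\zeta_b$.

In both expansions, the factors in each term are independent. Taking $s$-th moments term by term gives
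$$\sum_ne^{-n/N}\,\mathbb E(Z_n')^s\le C\sum_{k\ge0}\varepsilon^k\mathcal X^{k+1}<\infty .\qquad∎$$

We next estimate $\varepsilon$, uniformly in $s\in[\theta/2,\theta)$.

**Direction (P).** Using the same $\omega$ in both models gives
$$\varepsilon=(e^\delta-1)^s\le C\delta^s. \tag{7}$$
If $\log\zeta_1$ has a Gaussian density $f$, use instead the maximal coupling of the densities $f(x)$ and $f(x-\delta)$. Then
$$\varepsilon\le C\,\mathbb E\big[(\zeta_1')^s;\ \zeta_1'\ne\zeta_1\big]=C\int e^{sx}\big(f(x-\delta)-f(x)\big)_+dx\le C\delta. \tag{8}$$

**Direction (C).** Whenever $\lambda>0$, we have $\phi(\theta/2)<1$ and $\phi(\theta)\le1$. By convexity there is $c_1>0$ such that
$$\phi(s)\le1-c_1(\theta-s)\qquad(\theta/2\le s\le\theta). \tag{9}$$
Also $D_{0,n}\le\lambda\delta\,nK(n)\,\zeta_n\,e^{S_n+2\lambda\delta n}$. So if $4\lambda\delta\le c_1(\theta-s)$, then
$$\varepsilon\le C\delta^s\sum_{n\ge1}(nK(n))^s\,e^{-c_1(\theta-s)n/2}. \tag{10}$$

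*Proof of Theorem 2.* Given $k\geq 1$, fix $s<\theta<q$ so close to $\theta$ that $s\ge\theta/2$ and $2k(1-s/q)<s$. Let $N=\lceil\delta^{-k}\rceil$.

By (7) or (10), $\varepsilon\le C_s\delta^s$ for small $\delta$. Since $p=\theta$, (6) gives $\chi_{N^2}(s)\le C_{s,q}\,\delta^{-2k(1-s/q)}$. Thus Lemma 10 applies for small $\delta$, and $F(u_c+\delta)\le\delta^k/s$. ∎

## 5. The stretched-exponential upper bound

We now improve (6) to a polylogarithmic bound. Put $R(s)=0$ if $\lambda=0$, and $R(s)=\sum_{n\ge1}\phi(s)^n\in(0,\infty]$ if $\lambda>0$.

**Proposition 11.** Assume (K) and $u=u_c>u_a$. There are $\eta_0>0$ and $C$ such that, for $|s-\theta|\le\eta_0$ and $N\ge2$,
$$\chi_N(s)\le C\,(\mathbb EU_N^s)^2\,N^{(1-s/\theta)_+}\big(\log N+R(s)\big).$$

*Proof.* Since $1-\alpha\theta=\theta$, we can fix $\eta_0\in(0,\theta/2)$ such that $q:=\theta+2\eta_0<1$ and
$$1-\alpha s-2(1-s/q)\ge\theta/2\qquad\text{for }|s-\theta|\le\eta_0. \tag{11}$$
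By Theorem 1(b), Lemma 9 applies to this $q$. Write $w=\mathbb EU_N^s\ge1$.

*Step 1: decomposition.* For $1\le b\le n$ let $\hat Z_{b,n}=\zeta_bZ_{b,n}/\zeta_n$. It depends only on $(\omega_i)_{b\le i<n}$ and $(\tilde\omega_i)_{b<i\le n}$. The reflection $\omega_i\mapsto\omega_{n-i}$, $\tilde\omega_i\mapsto\tilde\omega_{n+1-i}$ shows that
$$(\hat Z_{n-m,n})_{0\le m<n}\ \overset{d}{=}\ (Z_m)_{0\le m<n}. \tag{12}$$
The step lengths of a path add up to $n$. Therefore
$$nZ_n=\sum_{0\le a<b\le n}(b-a)\,Z_a\,\xi_{a,b}\,Z_{b,n}\le C\zeta_n(A_n+B_n), \tag{13}$$
where
$$A_n=\sum_{0\le a<b\le n}(b-a)^{-\alpha}Z_a\hat Z_{b,n},\qquad B_n=\mathbf 1_{\{\lambda>0\}}\sum_{0\le a<b\le n}Z_a\,e^{S_b-S_a}\hat Z_{b,n}.$$
Neither $A_n$ nor $B_n$ depends on $\zeta_n$.

*Step 2: the terms $A_n$.* Fix $j\in\{1,2,4,\dots\}$ with $j\le N$. Define
$$I_k=[kj,(k+1)j)\cap\mathbb Z,\qquad V_k=\sum_{m\in I_k,\ m\le N}Z_m\qquad(k\ge0).$$
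At most $2N/j$ of the $V_k$ are nonzero, and $\sum_kV_k^q\le\sum_{m\le N}Z_m^q$. Hölder's inequality and Lemma 9 give
$$\sum_k\mathbb EV_k^s\le C\,(N/j)^{1-s/q}\,w. \tag{14}$$

If $a\in I_k$ and $j\le b-a<2j$, then $b\in I_{k+1}\cup I_{k+2}$. So for $n\le N$, the pairs with $j\le b-a<2j$ contribute at most $j^{-\alpha}\sum_kV_k\hat V_{k,n}$ to $A_n$, where
$$\hat V_{k,n}=\sum_{b\in I_{k+1}\cup I_{k+2},\ b\le n}\hat Z_{b,n}.$$
The variables $V_k$ and $\hat V_{k,n}$ are independent. By (12),
$$\mathbb E\hat V_{k,n}^s\le\sum_i\mathbb EV_i^s\ \mathbf 1\{n\in I_i+(I_{k+1}\cup I_{k+2})\}.$$
Each of these sumsets has at most $3j$ elements, so $\sum_{n\le N}\mathbb E\hat V_{k,n}^s\le3j\sum_i\mathbb EV_i^s$. Sum over $k$ and over dyadic $j\le N$, and use (14) and (11):
$$\sum_{n\le N}\mathbb EA_n^s\le Cw^2\sum_jj^{1-\alpha s}(N/j)^{2(1-s/q)}\le Cw^2N^{1-\alpha s}.$$

*Step 3: the terms $B_n$.* The three factors in each summand are independent. By (12), (5) and (11),
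$$\sum_{n\le N}\mathbb EB_n^s\le R(s)\,\chi_N(s)^2\le CR(s)\,w^2N^{1-\alpha s-\theta/2}.$$

*Step 4.* Inserting both estimates into (13) gives
$$\sum_{N/2<n\le N}\mathbb EZ_n^s\le Cw^2N^{1-s/\theta}\big(1+R(s)N^{-\theta/2}\big).$$
This holds for every $N\ge1$. Apply it with each $\lfloor N2^{-i}\rfloor\ge1$ in place of $N$ and sum over $i$, using that $U_N$ is nondecreasing. ∎

*Proof of the upper bound in Theorem 3.* Let $N$ be large, and set
$$s=\theta-\frac1{\log N},\qquad\delta=\delta_N=c_2(\log N)^{-1/\kappa}.$$
Lemma 8 with $r=\theta$ gives $\mathbb EU_{N^2}^s\le\theta\log N$, and (9) gives $R(s)\le C\log N$. Also $(N^2)^{1-s/\theta}=e^{2/\theta}$. Proposition 11 therefore yields
$$\chi_{N^2}(s)\le C(\log N)^3 .$$
For large $N$ we have $\delta^s\le2\delta^\theta$. This gives the following bounds.

- In direction (P), (7) gives $\varepsilon\le C\delta^\theta$.
- In the Gaussian case, (8) gives $\varepsilon\le C\delta$.
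- In direction (C), (10) applies because $\delta\log N\to0$. With (K), it gives $\varepsilon\le C\delta^s(\log N)^{1-\alpha s}\le C(\delta\log N)^\theta$.

In each case, the stated value of $\kappa$ gives $\varepsilon\le Cc_2^\theta(\log N)^{-3}$ for $c_2\le1$. Fix $c_2$ small. Lemma 10 then shows that, for all large $N$,
$$\Lambda_{u_c+\delta_N}(s)\le1/N,\qquad F(u_c+\delta_N)\le2/(\theta N). \tag{15}$$
Monotonicity of $F$ completes the proof. ∎

The same estimate controls the critical path. Earlier bounds on its number of contacts were powers of $N$; see [L].

**Corollary 12.** Assume (K) and $u=u_c>u_a$ in direction (P). Let $\mathbf P_N$ be the polymer measure, which picks a path from $0$ to $N$ with probability proportional to its weight. Let $L_N$ be the number of contacts. Then, for large $N$,
$$\mathbb E\,\mathbf P_N\big(L_N\ge C(\log N)^{1+1/\kappa}\big)\le1/N.$$
For Gaussian $\omega$ and $\beta>0$, the threshold is $C(\log N)^4$.

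*Proof.* Take $s$ and $\delta_N$ as above, and build $Z_N'$ from the same disorder as $Z_N$. Then $\mathbf P_N(L_N\ge k)\le(e^{-\delta_Nk}Z_N'/Z_N)^s$, and $Z_N\ge\frac12K(N)\zeta_N$. By (15),
$$\mathbb E(Z_N'/\zeta_N)^s=\mathbb E(Z_N')^s/\mathbb E\zeta_N^s\le C.$$
Hence $\mathbb E\,\mathbf P_N(L_N\ge k)\le CNe^{-s\delta_Nk}$, which gives the claim. ∎

## 6. Lower bounds

### The lower bound in Theorem 3

Assume (K) and $-\infty<u_a<u_c$. At $u_c$ we have $\phi(\theta)\le1$, which leaves two cases.

**Case A: $\lambda=0$, or $\phi(\theta)<1$ at $u_c$.**

Fix $r\in(\theta,1)$ such that either $\lambda=0$, or $\phi(r)<1$ for all $u$ near $u_c$. By (4), $\sup_n\mathbb E\,\xi_{0,n}^r\le C$ for $u$ near $u_c$. By convexity of $\phi$, the function $R$ is bounded on $[\theta,r]$ at $u_c$.

For small $\delta$, define
$$\eta=\frac{\alpha\theta^2\,\delta}{6(u_c-u_a)},\qquad s=\theta-\eta,\qquad M=\lceil\eta^{-10/\eta}\rceil,$$
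$$N=M^2,\qquad H=N^{4/(r-\theta)},\qquad t=(N^5H)^{1/\eta}.$$
Then $\log t\le C\delta^{-2}\log(1/\delta)$. It therefore suffices to derive a contradiction from the assumption $F(u_c+\delta)\le t^{-\theta}$.

*Step 1: a moment bound at $u_c+\delta$.* In this step all quantities are taken at $u_c+\delta$. Lemma 5 gives $\mathbb P(Z_n\ge x)\le CNx^{-\theta}$ for $1\le n\le N$ and $0<x\le t$. Let $T=\min(N,\inf\{n:Z_n\ge t\})$. Then
$$\mathbb P(T<N)\le CN^2t^{-\theta},\qquad\mathbb E[Z_a^s;\ a<T]\le CN/\eta\le CN^2 .$$
We apply Lemma 6 with $g=1/M$, and split $\rho$ into three parts. On the event $\{a<T\}$ we have $a<N$ and $Z_a<t$.

1. *The part with $\xi_{a,b}>H$.* The variable $\xi_{a,b}$ is independent of $\mathcal F_a$, and $\mathbb E[\xi_{a,b}^s;\xi_{a,b}>H]\le CH^{s-r}\le CN^{-4}$. Since $\sum_{b\ge1}e^{-b/M}\le M$, this part is at most $C\,N\cdot M\cdot N^2\cdot N^{-4}=C/M$.
2. *The part with $\xi_{a,b}\le H$ and $b<N$.* Here $T<N$. This part is at most $N^2t^sH\,\mathbb P(T<N)\le CN^4Ht^{-\eta}=C/N$.
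3. *The part with $\xi_{a,b}\le H$ and $b\ge N$.* This part is at most $NtH\sum_{b\ge N}e^{-b/M}\le2MNtHe^{-M}$. It tends to $0$ with $\delta$, because $\log(MNtH)=O(\eta^{-3})=o(M)$.

Hence $\Lambda_{u_c+\delta}(s)\le1/M$ for small $\delta$.

*Step 2: interpolation with the annealed critical point.* Write $u_c=(1-y)(u_c+\delta)+yu_a$, where $y=\delta/(u_c+\delta-u_a)$. Define $s^*$ by $1/s^*=(1-y)/s+y$. Convexity of $\log Z_n$ in $u$ and Hölder's inequality give
$$\|Z_n(u_c)\|_{s^*}\le\|Z_n(u_c+\delta)\|_s^{1-y}\,\|Z_n(u_a)\|_1^{y}\le e^{n/(sM)}.$$
Here $\|X\|_s=(\mathbb EX^s)^{1/s}$, and we used $\mathbb EZ_n(u_a)\le1$.

Since $1/s^*\le1/s-\alpha y$, we have $s^*\ge s+\alpha s^2y\ge\theta+2\eta$ for small $\delta$. Thus
$$\Lambda_{u_c}(\theta+2\eta)\le2/M.$$

*Step 3: contradiction at $u_c$.* Lemma 8 now gives $\mathbb EU_M^{\theta+\eta}\le e^2/\eta$. By Proposition 11,
$$\chi_M(\theta+\eta)\le C\eta^{-2}\log M\le C\eta^{-3}\log(1/\eta).$$
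On the other hand, Lemma 7 applies at the exponent $\theta+\eta$, with $\sigma=\eta/(2\theta)$. By (K), the series in that lemma is at most $C/\eta$. Therefore
$$\chi_M(\theta+\eta)\ge c\,\eta\,M^{\eta/(2\theta)}\ge c\,\eta^{-4}.$$
These two bounds are incompatible for small $\delta$.

**Case B: $\lambda>0$ and $\phi(\theta)=1$ at $u_c$.**

By strict convexity $\phi(1)>1$, so $F^{\rm ann}>0$ for every value of $h$. Since $u_a>-\infty$, we must be in direction (C).

Let $S$ be the walk at $u_c$. Under the probability measure $e^{\theta S_\ell}d\mathbb P$, its first $\ell$ increments are i.i.d. with mean $m=\frac{d\phi}{ds}(\theta)$ and finite variance. Chebyshev's inequality under that measure gives
$$\mathbb P\big(|S_\ell-m\ell|\le C\sqrt\ell\big)\ge\tfrac12e^{-\theta m\ell-C\sqrt\ell}.$$
We also have $Z_\ell(u_c+\delta)\ge\frac12K(\ell)\zeta_\ell\,e^{S_\ell+2\lambda\delta\ell}$, with $\zeta_\ell$ independent of $S_\ell$. So there is a constant $C_1$ such that
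$$\mathbb P\big(Z_\ell(u_c+\delta)\ge t\big)\ge e^{-\theta m\ell-C_1\sqrt\ell},\qquad\text{where }t=e^{m\ell+2\lambda\delta\ell-C_1\sqrt\ell}.$$
Take $\ell=\lceil C_2\delta^{-2}\rceil$ with $C_2$ large. This probability then exceeds the term $C\ell t^{-\theta}$ in Lemma 5, so it is at most $C\ell F(u_c+\delta)$. Hence $F(u_c+\delta)\ge e^{-C\delta^{-2}}$. This completes the proof of Theorem 3. ∎

### Proof of Theorem 4

For the pinning model, $u_a=-\log\mathbb Ee^{\beta\omega_1}-\log\sum_nK(n)$; see [T, (3.2)]. So at $u_c=u_a$ we have $\sum_n\mathbb E\,\xi_{0,n}=1$ and $\mathbb EZ_n\le1$.

Fix $s\in(\theta,1)$ so close to $1$ that $\sigma=\sigma(s)$ satisfies $1-s<\sigma/2$. Put $N=\lceil\delta^{-4/\sigma}\rceil$ and $J=\lceil N^{\sigma/2}\rceil$, so that $\delta J\ge N^{\sigma/4}$. At $u_c$, write $Z_n=Z_n^-+Z_n^+$, where $Z_n^-$ collects the paths with at most $J$ steps.

Since $\sum_n\mathbb EZ_n^-\le J+1$, concavity gives
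$$\sum_{n\le N}\mathbb E(Z_n^-)^s\le(N+1)^{1-s}(J+1)^s=o(N^\sigma).$$

Suppose that $F(u_c+\delta)\le N^{-1-1/(1-s)}$. Since $Z_n(u_c+\delta)\ge e^{\delta J}Z_n^+$, Lemma 5 gives, for $n\le N$ and small $\delta$,
$$\mathbb P(Z_n^+\ge N^{-1/s})\le CN^{-1/(1-s)}.$$
By Hölder's inequality,
$$\mathbb E(Z_n^+)^s\le N^{-1}+(\mathbb EZ_n)^s\,\mathbb P(Z_n^+\ge N^{-1/s})^{1-s}\le C/N.$$
Thus $\chi_N(s)\le C+o(N^\sigma)$, which contradicts Lemma 7 for small $\delta$. Hence $F(u_c+\delta)>N^{-1-1/(1-s)}\ge\delta^C$. ∎
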